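\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}\newcommand{\cX}{\mathcal X}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ii}{\sqrt{-1}}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}

\begin{document}

\title{Modified diagonal cycle, Fermat curves and the Hodge index conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
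Beilinson's Hodge index conjecture predicts that the height pairing is positive definite on the primitive homologically trivial 1-cycles of a threefold over a number field. We prove this for the span of the modified diagonal cycle of a Fermat curve and its translates by the deck group in each factor, when the degree $p$ is a sufficiently large prime. This space has dimension $p^4+O(p^3)$. We determine exactly which character components of the cycle vanish in the Chow group, and we give a local formula for the height of every component. For the cyclic quotients of the Fermat curve, we also find the asymptotics of all these heights.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Modified diagonal cycle}
Let $X$ be a smooth projective connected curve of genus $g\geq 2$ over $\overline\BQ\subset\BC$. Chow groups have $\BQ$-coefficients unless stated otherwise. Let $\xi\in\Ch^1(X)$ be the canonical class divided by $2g-2$. The modified diagonal cycle of Gross and Schoen \cite{GS} is
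$$\Delta_\xi=\Delta_{123}-\Delta_{12}-\Delta_{13}-\Delta_{23}+\Delta_1+\Delta_2+\Delta_3\in\Ch^2(X^3),$$
where $\Delta_I$ is the diagonal in the factors indexed by $I$, times $\xi$ in the other factors. It is homologically trivial. It is also primitive: its product with the ample class $\sum_i \mathrm{pr}_i^*\xi$ is zero.

The Beilinson--Bloch height pairing $\langle\ ,\ \rangle$ is defined unconditionally for the cycles considered here \cite{GS,Kun}. We normalize all heights and arithmetic intersection numbers by dividing by the degree of the ground field.

\subsection{Hodge index conjecture}
Beilinson's Hodge index conjecture \cite[\S 5]{Bei} asserts that
\begin{equation}\label{HI}
\langle z,z\rangle>0
\end{equation}
for every nonzero primitive homologically trivial $z\in\Ch^2(X^3)$. Besides fixing a sign, it says that the height detects rational equivalence. Its case $z=\Delta_\xi$ is \cite[Conjecture 1.4.1]{Zha}. The images of $\Delta_\xi$ under correspondences are considered in \cite[\S 2]{Zha}.

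For hyperelliptic curves, $\Delta_\xi=0$ by \cite{GS}. Zhang \cite{Zha} expressed $\langle\Delta_\xi,\Delta_\xi\rangle$ through the self-intersection of the dualizing sheaf. Gao and Zhang \cite{GZ} proved generic positivity on the moduli space of curves, which does not decide the sign for a given curve. For bielliptic Picard curves, Laga and Shnidman \cite{LS} reduced the height to a N\'eron--Tate height.

For Fermat curves and their quotients, the closely related Ceresa cycle has been studied through Abel--Jacobi maps, starting with Harris \cite{Har} and Bloch \cite{Blo}. See also \cite{Ots,EM,Nem}. These works prove nontriviality in many cases, but do not give the sign of the height. In some composite degrees there are nonhyperelliptic quotients whose Abel--Jacobi class is torsion \cite{LiS}.

\subsection{Fermat curves}\label{sec:fermat}
Let $p\geq5$ be a prime. From now on, $X$ is the Fermat curve of degree $p$, with function field $\overline\BQ(z^{1/p},(1-z)^{1/p})$. It is a cover of the $z$-line with group $G=\mu_p\times\mu_p$, branched over $0,1,\infty$. We write the characters of $G$ as triples $(a,b,c)\in\BF_p^3$ with $a+b+c=0$, so that $(a,b,c)$ is the character of $z^{a/p}(1-z)^{b/p}$. The characters with no zero entry occur once in $H^1(X,\BC)$, and the others do not occur.

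Let $W\subset\Ch^2(X^3)$ be the span of the translates of $\Delta_\xi$ under $G^3$. All its elements are primitive and homologically trivial.

\begin{defn}
A $3\times3$ matrix with entries in an abelian group is \emph{admissible} if it has no zero entry and all its rows and columns have sum zero. It is \emph{degenerate} if it has two equal rows or two equal columns.
\end{defn}

Rows are indexed by $j\in\{0,1,\infty\}$ and columns by $i\in\{1,2,3\}$. The columns of an admissible matrix $A$ over $\BF_p$ form a character of $G^3$. Let $\Delta_A\in W_\BC$ be the corresponding component of $\Delta_\xi$. The $\Delta_A$ span $W_\BC$ and are orthogonal for the hermitian extension of the height pairing. Put
$$h(A)=\langle\Delta_A,\overline{\Delta_A}\rangle .$$

\begin{thm}\label{thm:main}
There are absolute constants $p_0$ and $c_0>0$ with the following property. Let $p\geq p_0$ and let $A$ be an admissible matrix over $\BF_p$.

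(1) If $A$ is degenerate, then $\Delta_A=0$.

(2) If $A$ is not degenerate, then $h(A)\geq c_0\,p^{-2}\log p$.
\end{thm}

\begin{cor}\label{cor:main}
For $p\geq p_0$, the height pairing is positive definite on $W_\BR$. In particular, the conjecture \eqref{HI} holds on $W$. The dimension of $W$ is the number of nondegenerate admissible matrices, which is $p^4+O(p^3)$.
\end{cor}

Let $\ell$ be the line in the character group spanned by a triple $(a,b,c)$ with no zero entry. It defines the quotient
$$X_\ell:\ y^p=z^a(1-z)^b$$
of genus $(p-1)/2$. Let $W_\ell$ be the span of the $\mu_p^3$-translates of the modified diagonal cycle of $X_\ell$. Pullback identifies $W_{\ell,\BC}$ with the span of those $\Delta_A$ whose columns lie in $\ell$, and it multiplies heights by $p^3$. This gives the following.

\begin{cor}
For $p\geq p_0$, the height pairing is positive definite on $W_{\ell,\BR}$. If $a,b,c$ are distinct, then $\dim W_\ell=(p-1)(p-5)$.
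\end{cor}

When the Jacobian of $X_\ell$ is simple, its endomorphism algebra is $\BQ(\mu_p)$. In that case $W_\ell$ contains the images of the modified diagonal cycle under all triples of divisorial correspondences.

The heights can be described more precisely. For $w\in\BZ^3$ with sum zero, put $|w|=\max|w_k|=\frac12\sum|w_k|$. Given a row or column of $A$, consider the vectors $w\in\BZ^3$ of sum zero which reduce to a nonzero multiple of it. One with $|w|$ minimal is called a \emph{minimal vector}, and this minimum is the \emph{size} of the row or column. Minimal vectors are primitive, and sizes are at least 2. Let $\Sigma(A)$ be the sum of the reciprocals of the six sizes.

\begin{thm}\label{thm:asym}
Let $A$ be an admissible matrix over $\BF_p$, of rank $r\in\{1,2\}$.

(1) With absolute implied constants,
$$\Big(1+\frac r2-\Sigma(A)\Big)\log p-O(1)\leq p^2h(A)\leq\Big(1+\frac r2\Big)\log p+O(1).$$

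(2) Assume $r=1$. Let $u$ and $v$ be minimal vectors for the rows and the columns respectively. Then $p^2h(A)=(c(u,v)+o(1))\log p$ as $p\to\infty$, uniformly in $A$, where
$$c(u,v)=\frac32-\frac3{|u|}-\frac3{|v|}+\frac{\sum_{i,j}\gcd(u_i,v_j)-4}{|u|\,|v|}.$$
\end{thm}

Summing (1) over $A$ gives $\langle\Delta_\xi,\Delta_\xi\rangle\sim2p^2\log p$. We have not computed $p_0$, and we prove nothing about cycles outside $W$.

\subsection{Complex multiplication}
The proof uses the fact that $h^1(X)$ is a sum of motives of rank one after extending coefficients. By Kimura's theory \cite{Kim}, a symmetric cycle on the square of such a motive is zero. This principle was applied to diagonal cycles by Qiu and Zhang \cite{QZ} and by Qiu \cite{Qiu}. Here we insert it into a formula of Zhang \cite{Zha} to compute the components that do \emph{not} vanish. It turns $h(A)$ into the self-intersection of a vertical divisor plus an archimedean term.

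The resulting local terms are not all positive. We estimate them by replacing the thrice-punctured sphere with three half-lines, in the spirit of the usual comparison of degenerating Riemann surfaces with metrized graphs. Positivity appears only after averaging over all complex embeddings.

\subsection{Structure of the paper}
Section \ref{sec:local} proves Theorem \ref{thm:main} (1) and the local formula, for every $p\geq5$. Section \ref{sec:energy} estimates the archimedean terms. Section \ref{sec:av} averages them and completes the proofs.

\section{A local formula for the heights}\label{sec:local}

\subsection{Vanishing results}
Let $o\in X$ be a point above $0$, $1$ or $\infty$. In the plane model of $X$, the divisor $p\,o$ is cut out by a line. Hence $[o]=\xi$. Put
$$\delta=[\Delta]-o\times X-X\times o\in\Ch^1(X^2).$$
The line bundles on $X^2$ that are trivial on $o\times X$ and $X\times o$ are the divisorial correspondences. They form a ring with identity $\delta$, isomorphic to the endomorphism ring of the Jacobian $J$.

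For a character $\chi$ of $G$, let $\delta_\chi\in\Ch^1(X^2)_\BC$ be the divisorial correspondence given by the idempotent of $\chi$. Then $\sum_\chi\delta_\chi=\delta$, and $\delta_\chi=0$ if $\chi$ has a zero entry.

In each factor, the correspondences $o\times X$ and $X\times o$ kill $\Delta_\xi$. So the $(\chi_1,\chi_2,\chi_3)$-component of $\Delta_\xi$ is
$$(\delta_{\chi_1}\times\delta_{\chi_2}\times\delta_{\chi_3})_*\Delta_\xi .$$
Since the diagonal copy of $G$ fixes $\Delta_\xi$, this is zero unless the $\chi_i$ are the columns of an admissible matrix. Permuting the columns of $A$ does not change $h(A)$.

\begin{lem}\label{lem:van}
If $A$ is degenerate, then $\Delta_A=0$.
\end{lem}
\begin{proof}
Suppose that two columns equal $\chi$. The motive $(X,\delta_\chi)$ is finite-dimensional, and its cohomology is odd of dimension one. Therefore its symmetric square is zero; see \cite{Kim} and \cite[Corollary 2.2.3 and its proof]{Qiu}. As $\Delta_\xi$ is symmetric, $\Delta_A=0$.

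Suppose that two rows are equal, say the first two. Then all columns lie in the line $\ell$ spanned by $(1,1,-2)$. The curve $X_\ell:y^p=z(1-z)$ is hyperelliptic, and its point above $\infty$ is a Weierstrass point. The pushforward of $\Delta_\xi$ to $X_\ell^3$ is $p$ times the modified diagonal cycle based at this point, which is zero by \cite{GS}. Pulling back to $X^3$ and taking the $A$-component gives $\Delta_A=0$.
\end{proof}

\subsection{Reduction of the Fermat curve}
Let $K\supset\BQ(\mu_p)$ be a sufficiently large number field. Let $\cX$ be the minimal regular model of $X$ over $O_K$, which we may assume semistable. It is smooth away from $p$. At a place above $p$, normalize $|p|=p^{-1}$ and choose $\varpi$ with $|\varpi|=|p|^{p/(2p-2)}$. For $\ell$ spanned by $(a,b,c)$, put $z_\ell=a/(a+b)$, using integer lifts of $a$ and $b$. The following is well known, see \cite{CM}. We include the short argument.

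\begin{lem}\label{lem:red}
At a place above $p$, the curve $X_\ell$ has good reduction, and its special fiber lies over the generic point of the disc $|z-z_\ell|\leq|\varpi|$. There is exactly one point of $X$ over this generic point, and it corresponds to a component $Y_\ell$ of the special fiber of $\cX$. The $Y_\ell$ are $G$-stable, all other components are rational, and $J$ has good reduction.
\end{lem}
\begin{proof}
The function $z^a(1-z)^b$ has a critical point at $z_\ell$, where its value and its second derivative are units. Choose $\varrho$ with $\varrho^{p-1}=-p$. Substitute $z=z_\ell+\varrho^{p/2}w$ and, after scaling $y$ by a constant, $y=1+\varrho y'$. The equation reduces to $y'^p-y'=\text{unit}\cdot w^2$, which has genus $(p-1)/2$. This proves the first assertion.

Every extension of this valuation to $X$ has residual genus at least $(p-1)/2$, so it appears in $\cX$. There are $p-2$ lines $\ell$, and the $z_\ell$ are distinct modulo $p$. Since $g=(p-1)(p-2)/2$, the other assertions follow by counting genera.
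\end{proof}

\subsection{Archimedean terms}\label{sec:arch}
Let $\nu$ be a multivalued 2-form on $\BP^1(\BC)\setminus\{0,1,\infty\}$ whose monodromy is a unitary character. Its \emph{energy} is
$$E(\nu)=\sup_{\cD(f)\leq1}\Big|\int\nu\bar f\Big|^2,\qquad \cD(f)=\frac1{2\pi}\int|\nabla f|^2,$$
where $f$ runs over the functions with the same monodromy. The same formula defines the energy $E_X(\nu)$ of a 2-form of total mass zero on $X(\BC)$. Equivalently, $E_X(\nu)=\iint \mathsf g(x,y)\nu(x)\bar\nu(y)$ for a Green function $\mathsf g$ with singularity $-\log|x-y|$.

Let $x=(x_{ji})$ be an admissible matrix over $\BR/\BZ$. For each column $i$ there is a unique sign $\epsilon_i$ such that the fractional parts $a_{ji}=\{\epsilon_ix_{ji}\}$ satisfy $\sum_ja_{ji}=1$. We call $\epsilon_i$ the \emph{sign of the column}. Put
$$\gamma(a)=\frac{\Gamma(a)}{\Gamma(1-a)},\qquad \beta_i=\prod_j\gamma(a_{ji})^{-1},\qquad
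\omega_i=\sqrt{\frac{\beta_i}\pi}\,z^{a_{0i}-1}(1-z)^{a_{1i}-1}dz,$$
$$\mu_i=\frac{\ii}2\,\omega_i\wedge\bar\omega_i,\qquad \eta=\frac{\ii}2\,\omega_1\wedge\bar\omega_2 .$$
By the complex beta integral, $\mu_i$ has total mass 1. Define
$$\lambda(x)=\begin{cases}\frac12E(\mu_1-\mu_2)&\text{if }\epsilon_1=\epsilon_2,\\[2pt]
\frac12E(\mu_1-\mu_2)-E(\eta)&\text{if }\epsilon_1\neq\epsilon_2.\end{cases}$$
For a function $\Phi$ of $x$ and an admissible matrix $A$ over $\BF_p$, write
$$\Av\Phi=\frac1{p-1}\sum_{k\in\BF_p^\times}\Phi(kA/p).$$

\subsection{The formula}
Let $\cJ$ be the abelian scheme over $O_K$ extending $J$. The Abel--Jacobi map based at $o$ extends to $\cX\to\cJ$. A divisorial correspondence $t$ is the pullback of a bi-additive line bundle on $J\times J$. Pulling back its canonical extension and metric gives a hermitian line bundle $\wh t$ on $\cX\times\cX$, which is trivial on $o\times\cX$ and $\cX\times o$. Zhang \cite[Theorem 2.3.5]{Zha} proved that
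\begin{equation}\label{zhang}
\langle\Delta_\xi,(t_1\times t_2\times t_3)_*\Delta_\xi\rangle=\wh t_1\cdot\wh t_2\cdot\wh t_3 .
\end{equation}
We extend this identity $\BC$-linearly.

\begin{thm}\label{thm:local}
Let $A$ be an admissible matrix of rank $r$ over $\BF_p$. Then
$$p^2h(A)=\Av\lambda+(r-1)\frac{p\log p}{2(p-1)}.$$
\end{thm}
\begin{proof}
Let $\chi_1,\chi_2,\chi_3$ be the columns, and write $\delta_i=\delta_{\chi_i}$. By orthogonality, $h(A)=\langle\Delta_\xi,\Delta_A\rangle$. By \eqref{zhang} and Lemma \ref{lem:van},
$$h(A)=\wh\delta_1\cdot\wh\delta_2\cdot\wh\delta,\qquad \wh\delta_1^{\,2}\cdot\wh\delta=\wh\delta_2^{\,2}\cdot\wh\delta=0 .$$
Hence
\begin{equation}\label{square}
h(A)=-\tfrac12(\wh\delta_1-\wh\delta_2)^2\cdot\wh\delta .
\end{equation}
We compute this with a rational section of $\wh\delta$ whose divisor is $\Delta-o\times\cX-\cX\times o$ plus a vertical divisor. The two axes contribute nothing. There remain the vertical divisor, the archimedean integrals and the diagonal.

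\emph{The vertical divisor.} Let $Y,Y'$ be components of a fiber of $\cX$. We claim that $\wh\delta_\chi\cdot\wh\delta_\psi$ has degree zero on $Y\times Y'$ whenever $\chi+\psi\neq0$. If $Y$ is rational, it is contracted in $\cJ$ and the claim is clear. Otherwise $Y$ is $G$-stable by Lemma \ref{lem:red}. The group $G\times1$ then preserves the degree, but it acts on $\wh\delta_\chi\cdot\wh\delta_\psi$ by a nontrivial character. This proves the claim. Since $2\chi_1$, $2\chi_2$ and $\chi_1+\chi_2$ are nonzero, the vertical divisor contributes nothing.

\emph{The archimedean integrals.} Fix a complex embedding of $K$. The curvature of $\wh\delta$ is
$$-\frac{\ii}2\sum_\omega\big(\omega(x)\wedge\bar\omega(y)+\omega(y)\wedge\bar\omega(x)\big),$$
where $\omega$ runs over an orthonormal basis of holomorphic eigenforms of $G$. The curvature of $\wh\delta_i$ is one of these $2g$ summands. The form occurring in it is the pullback of $p^{-1}\omega_i$, formed with the matrix $kA/p$. Here $k\in\BF_p^\times$ depends on the embedding and takes each value equally often. The sign $\epsilon_i$ determines in which variable the summand is holomorphic.

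It follows that $c_1(\wh\delta_i)^2=0$. The product $c_1(\wh\delta_1)c_1(\wh\delta_2)$ is zero if $\epsilon_1=\epsilon_2$. Otherwise it is $-p^{-4}\eta(x)\bar\eta(y)$, up to exchanging $x$ and $y$. Minus the logarithm of the norm of our section is a Green function plus functions of $x$ and of $y$ alone, and $\eta$ has mass zero on $X(\BC)$. So when $\epsilon_1\neq\epsilon_2$, the embedding contributes
$$-E_X(p^{-2}\eta)=-p^{-2}E(\eta)$$
to \eqref{square}, before averaging over the embeddings.

\emph{The diagonal.} Let $L_i=-\wh\delta_i|_\Delta$. The remaining term is $-\frac12(L_1-L_2)^2$. The curvature of $L_i$ is the pullback of $p^{-2}\mu_i$, so $L_i$ has degree one. Its class on $X$ is $G$-invariant, so it equals $\xi$. Thus $L_1-L_2$ is vertical, and its self-intersection is a sum of local terms determined by its curvatures. A complex embedding contributes $\frac12p^{-2}E(\mu_1-\mu_2)$ to \eqref{square}. The places of good reduction contribute nothing.

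Consider a place above $p$, and let $\ell_i$ be the line through $\chi_i$. The class $L_i$ is pulled back from the smooth model of $X_{\ell_i}$. So it has degree one on $Y_{\ell_i}$ and degree zero on every other component. If $r=1$, then $\ell_1=\ell_2$ and there is no contribution. If $r=2$, then up to a constant $L_1-L_2$ is given at this place by the model function
$$p^{-2}\big(\log\max(|z-z_{\ell_1}|,|\varpi|)-\log\max(|z-z_{\ell_2}|,|\varpi|)\big),$$
because both have the same degrees on all vertical curves by Lemma \ref{lem:red}. This function takes the value $p^{-2}\log|\varpi|$ at $Y_{\ell_1}$ and the opposite value at $Y_{\ell_2}$. Its self-intersection is therefore $2p^{-2}\log|\varpi|$. Together, the places above $p$ contribute $-p^{-2}\log|\varpi|$ to \eqref{square}. Adding all terms proves the theorem.
\end{proof}

\section{Energy estimates}\label{sec:energy}

In this section, $x$ is an admissible matrix over $\BR/\BZ$, and all implied constants are absolute.

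\subsection{The main estimate}
Let $\|\cdot\|$ be the distance to the nearest integer. Put
$$b_{ji}=\|x_{ji}\|,\qquad C_i=\frac12\sum_jb_{ji},\qquad R_j=\frac12\sum_ib_{ji},\qquad m_{ji}=1-\frac{b_{ji}}{C_i}.$$
The triangle inequality gives $b_{ji}\leq\min(C_i,R_j)$. Thus $0\leq m_{ji}\leq1$. Also $\sum_jm_{ji}=1$.

\begin{prop}\label{prop:energy}
There is a function $\tau=\tau(x)$ with values in $[0,1]$ such that
\begin{equation}\label{lambda}
\lambda=\frac18\sum_j\Big(\frac1{b_{j1}}+\frac1{b_{j2}}\Big)-\frac N2+O\Big(\sum_{j,i}b_{ji}^{-1/2}\Big),
\end{equation}
where
\begin{equation}\label{N}
N=\frac1{C_1}+\frac1{C_2}+\frac\tau{C_3}+\sum_j\frac{m_{j1}m_{j2}}{R_j}.
\end{equation}
It has the following properties.

(1) If $\epsilon_1=\epsilon_2$, then $\tau=0$.

(2) We have $1-\tau=O(C_3/\min_jb_{j1})$.
\end{prop}

The proof occupies the rest of this section. Let $z_0=z$, $z_1=1-z$ and $z_\infty=1/z$. Let $D_j$ be the punctured disc $0<|z_j|<1/3$, with coordinates $z_j=\frac13e^{-s+\ii\theta}$, $s>0$. Let $P$ be the compact complement of the three discs. We use the measure $d\theta/2\pi$ on circles.

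The Hilbert space of test functions in the definition of $E$ is an orthogonal sum $\cH'\oplus\cH''$. Here $\cH'$ consists of the functions vanishing on $P$, and $\cH''$ of those harmonic on each $D_j$. If the monodromy is trivial, we work modulo constants. Accordingly, $E=E'+E''$.

\subsection{Contribution of the discs}
Put $\wt m_{ji}=9^{-a_{ji}}\beta_i/a_{ji}$.

\begin{lem}\label{lem:mass}
We have $\wt m_{ji}=m_{ji}+O(b_{ji})$. If $a_{ji}>1/2$, then $m_{ji}=0$.
\end{lem}
\begin{proof}
We drop $i$ and take $j=0$. Write $\gamma(a)=\frac{1-a}a\gamma_0(a)$. The function $\gamma_0$ is smooth and positive on $[0,1]$, with $\gamma_0(0)=1$ and $\gamma_0(a)\gamma_0(1-a)=1$. Note that $C=\min(\frac12,1-\max_ja_j)$.

If $a_0>1/2$, then $b_0=C=a_1+a_\infty$. So $m_0=0$, and $\beta=O(a_1a_\infty/b_0)=O(b_0)$.

If $a_0\leq1/2$, then $\prod_j\gamma_0(a_j)=1+O(a_0)$. Hence
$$\wt m_0=\frac{a_1a_\infty}{(1-a_1)(1-a_\infty)}+O(a_0)=1-\frac{a_0}{(1-a_1)(1-a_\infty)}+O(a_0).$$
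Finally, $1/((1-a_1)(1-a_\infty))=1/C+O(1)$ in this case.
\end{proof}

Fix $j$, and abbreviate $a_i=a_{ji}$ and $\wt m_i=\wt m_{ji}$. On $D_j$, the densities of $\mu_i$ and $\eta$ with respect to $ds\,d\theta/2\pi$ are
\begin{equation}\label{dens}
2a_i\wt m_ie^{-2a_is}\quad\text{and}\quad 2\sqrt{a_1a_2\wt m_1\wt m_2}\;e^{-(a_1+a_2)s+\ii(a_1-a_2)\theta},
\end{equation}
up to factors $1+O(e^{-s})$ and, for $\eta$, a constant of modulus one. On $P$ the densities are bounded.

If $f\in\cH'$ and $\cD(f)\leq1$, the $L^2$-norm of $f$ on the circle at distance $s$ is at most $\sqrt s$. So replacing the forms by their main terms \eqref{dens} changes $\sqrt{E'}$ by $O(1)$. The energies of the main terms, computed next, are $O(\sum b_{ji}^{-1})$. Thus $E'$ itself changes by $O(\sum b_{ji}^{-1/2})$.

The main term of $\mu_1-\mu_2$ is radial. Integration by parts shows that its energy on $D_j$ is
$$\int_0^\infty\big(\wt m_1e^{-2a_1s}-\wt m_2e^{-2a_2s}\big)^2ds=\frac{\wt m_1^2}{4a_1}+\frac{\wt m_2^2}{4a_2}-\frac{\wt m_1\wt m_2}{a_1+a_2}.$$
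The main term of $\eta$ has a single Fourier mode. Put $k=a_1+a_2$ and $d=|a_1-a_2|$. The bounded solution of $-U''+d^2U=e^{-ks}$ with $U(0)=0$ is $U=(e^{-ds}-e^{-ks})/(4a_1a_2)$. So the energy of this main term is
$$4a_1a_2\wt m_1\wt m_2\int_0^\infty Ue^{-ks}ds=\wt m_1\wt m_2\Big(\frac1{2\max(a_1,a_2)}-\frac1{2(a_1+a_2)}\Big).$$
Therefore the main terms on $D_j$ contribute
$$\frac{\wt m_1^2}{8a_1}+\frac{\wt m_2^2}{8a_2}-\frac{\wt m_1\wt m_2}{2R'}$$
to $\lambda$, where $R'=a_1+a_2$ if $\epsilon_1=\epsilon_2$, and $R'=\max(a_1,a_2)$ otherwise.

If $a_1+a_2\leq1/2$, then $R'=R_j$. If $a_1+a_2>1/2$, then $R'>1/4$, and either $R_j>1/4$ or $m_{j1}m_{j2}=0$. In both cases, Lemma \ref{lem:mass} shows that the contribution equals
$$\frac{m_{j1}^2}{8b_{j1}}+\frac{m_{j2}^2}{8b_{j2}}-\frac{m_{j1}m_{j2}}{2R_j}+O(1).$$
We have $\sum_jm_{ji}^2/b_{ji}=\sum_j1/b_{ji}-4/C_i$. Hence $E'$ accounts for all of \eqref{lambda} except the term $-\tau/(2C_3)$.

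\subsection{Contribution of the compact part}
Let $\phi$ be a single-valued function on $P$ with mean zero and Dirichlet integral at most one. Extend it to a bounded harmonic function on each disc. By the Poincar\'e inequality and the trace theorem, its $L^2$-norms on $P$ and on all circles $s=\text{const}$ are $O(1)$. By \eqref{dens},
\begin{equation}\label{phi}
\int|\phi|\,(\mu_1+\mu_2+|\eta|)=O(1).
\end{equation}
As $\mu_1-\mu_2$ has mass zero, this gives $E''(\mu_1-\mu_2)=O(1)$.

If $\epsilon_1=\epsilon_2$, we set $\tau=0$, and \eqref{lambda} follows. If $\epsilon_1\neq\epsilon_2$, we set $\tau=\min(1,2C_3E''(\eta))$. Then \eqref{lambda} follows from the next lemma.

\begin{lem}
If $\epsilon_1\neq\epsilon_2$, then $\sqrt{E''(\eta)}\leq(2C_3)^{-1/2}+O(1)$.
\end{lem}
\begin{proof}
The exponent of the monodromy of $\eta$ at $j$ is $a_{j1}-a_{j2}\equiv-\epsilon_1x_{j3}$. Choose a real representative $d_j$ with $|d_j|=b_{j3}$. Let $f\in\cH''$ with $\cD(f)\leq1$. On $D_j$ it has an expansion
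\begin{equation}\label{fourier}
f=\sum_{n\in d_j+\BZ}f_ne^{-|n|s+\ii n\theta},
\end{equation}
with Dirichlet integral $\sum|n||f_n|^2\geq b_{j3}\|f\|_{L^2(\partial D_j)}^2$.

Let $c$ be the mean of $|f|$ on $P$, and let $\phi$ be the harmonic extension of $(|f|-c)|_P$. Since $|\nabla|f||\leq|\nabla f|$, the estimates above apply to $\phi$. In particular $\|f\|_{L^2(\partial D_j)}=c+O(1)$. Summing over $j$ gives $c\leq(2C_3)^{-1/2}+O(1)$.

As $|f|$ is subharmonic on the discs, $|f|\leq c+\phi$ everywhere. Also $\int|\eta|\leq1$ by the Cauchy--Schwarz inequality. So \eqref{phi} gives $|\int\eta\bar f|\leq c+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy} (2)]
Put $q=C_3/\min_jb_{j1}$. We may assume that $q$ is small. Then the second column is close to the negative of the first. So $\epsilon_1\neq\epsilon_2$, and $d_j=a_{j1}-a_{j2}$.

Let $\sigma$ be the phase of $z^{d_0}(1-z)^{d_1}$, so that $\eta\bar\sigma=|\eta|$. Let $\psi\in\cH''$ agree with $\sigma$ on $P$. On $D_j$, the function $\sigma e^{-\ii d_j\theta}$ differs from a constant of modulus one by $O(C_3)$ in the $C^2$-norm. By \eqref{fourier},
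$$\cD(\psi)=2C_3+O(C_3^2),\qquad \psi-\sigma=O(C_3(1+s))\ \text{ on }D_j .$$
With \eqref{dens}, this gives $\int\eta\bar\psi=\int|\eta|+O(q)$. The complex beta integral gives
$$\int|\eta|=\prod_j\frac{\gamma\big((a_{j1}+a_{j2})/2\big)}{\sqrt{\gamma(a_{j1})\gamma(a_{j2})}}=1+O(q).$$
Hence $2C_3E''(\eta)\geq1-O(q)$.
\end{proof}

\section{Positivity of the heights}\label{sec:av}

\subsection{Averages over the embeddings}
Let $A$ be an admissible matrix of rank $r$ over $\BF_p$. We have $\Av(b_{ji}^{-1})=2\log p+O(1)$ and $\Av(b_{ji}^{-1/2})=O(1)$. Theorem \ref{thm:local} and Proposition \ref{prop:energy} therefore give
\begin{equation}\label{hN}
p^2h(A)=\Big(1+\frac r2\Big)\log p-\frac12\Av N+O(1).
\end{equation}

\begin{lem}\label{lem:lattice}
If the $i$-th column has size $H$, then $\Av(1/C_i)=\frac2H\log p+O(1)$. The same holds for a row and $1/R_j$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the lattice of $w\in\BZ^3$ with sum zero which reduce to a multiple of the column. It has index $p$ in the lattice of all vectors with sum zero, and its first minimum is $H$. The $k\in\BF_p^\times$ with $C_i<1/2$ correspond bijectively to the $w\in\Lambda$ with $0<|w|<p/2$, and then $C_i=|w|/p$. Thus
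$$\Av(1/C_i)=\frac p{p-1}\sum_{w\in\Lambda,\ 0<|w|<p/2}\frac1{|w|}+O(1).$$
The multiples of a minimal vector contribute $\frac2H\log p+O(1)$. By Minkowski's second theorem, the number of other vectors with $|w|\leq T$ is $O(T^2/p)$. So they contribute $O(1)$.
\end{proof}

Put $N^*=\sum_i1/C_i+\sum_j1/R_j$. Then
\begin{equation}\label{Nstar}
0\leq N\leq N^*,\qquad \Av N^*=2\Sigma(A)\log p+O(1).
\end{equation}
With \eqref{hN}, this proves Theorem \ref{thm:asym} (1).

We also need two sharper comparisons:
\begin{equation}\label{comp}
N=\sum_i\frac1{C_i}+O\Big(\sum_j\frac1{R_j}\Big),\qquad N=\sum_j\frac1{R_j}+O\Big(\sum_i\frac1{C_i}\Big).
\end{equation}
For the first, Proposition \ref{prop:energy} (2) gives $(1-\tau)/C_3=O(1/(C_3+\min_jb_{j1}))$, and $R_j\leq b_{j1}+C_3$. For the second, use $1-m_{j1}m_{j2}\leq R_j/C_1+R_j/C_2$.

\subsection{Matrices of rank one}

\begin{proof}[Proof of Theorem \ref{thm:asym} (2)]
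It is enough to treat a sequence of pairs $(p,A)$ with $p\to\infty$, and we may pass to subsequences. If $|u|\to\infty$, then \eqref{hN}, \eqref{comp} and Lemma \ref{lem:lattice} give
$$p^2h(A)=\Big(\frac32-\frac3{|v|}+o(1)\Big)\log p .$$
This is the claim, since $\gcd(u_i,v_j)\leq|v|$. The case $|v|\to\infty$ is the same.

So let $u$ and $v$ be fixed. The entries of each are pairwise coprime. Scaling $A$ does not change $h(A)$, by Theorem \ref{thm:local}. Thus we may assume that $A$ is the reduction of $B=(v_ju_i)$. Order the columns so that $|u_3|=|u|$. Then $u_1u_2>0$. Put $g_{ji}=\gcd(u_i,v_j)$.

Each term $\Phi$ of \eqref{N}, evaluated at $tB$, is a function of $t\in\BR/\BZ$ which is bounded away from finitely many rational points $t_0$. We will see that $|\varepsilon|\,\Phi((t_0+\varepsilon)B)$ has a limit as $\varepsilon\to0$ at each of them. If $n(\Phi)$ is the sum of these limits, then $\Av\Phi=(2n(\Phi)+o(1))\log p$.

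First, $n(1/C_1)=n(1/C_2)=1/|v|$.

Next, $C_3$ vanishes at the $|u|$ points with $t_0u_3\in\BZ$, and near them $C_3=|\varepsilon||u||v|$. There are three cases.
\begin{itemize}
\item No $t_0v_j$ is an integer. Then no $t_0v_ju_1$ is an integer, and $\tau\to1$ by Proposition \ref{prop:energy} (2).
\item $t_0=0$. Then $\epsilon_1=\epsilon_2$ because $u_1u_2>0$. So $\tau=0$.
\item $t_0\neq0$ and $t_0v_j\in\BZ$ for some $j$, necessarily unique. In each of the first two columns of $t_0B$, exactly the $j$-th entry is an integer. The sign of column $i$ near $t_0$ is then the sign of $\varepsilon v_ju_i$. So again $\tau=0$.
\end{itemize}
The last two cases comprise $1+\sum_j(g_{j3}-1)$ points. Hence
$$n(\tau/C_3)=\frac{|u|+2-\sum_jg_{j3}}{|u||v|}.$$

Finally, $R_j$ vanishes at the $|v_j|$ points with $t_0v_j\in\BZ$, and near them $R_j=|\varepsilon||v_j||u|$. Put $y_j=|v_j|/|v|$. At such a point, $m_{ji}$ tends to $1-y_j$ if $t_0u_i\in\BZ$, and to $1$ otherwise. The former holds for both $i=1,2$ only at $t_0=0$. Thus
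$$n\Big(\frac{m_{j1}m_{j2}}{R_j}\Big)=\frac{|v_j|-(g_{j1}+g_{j2})y_j+y_j^2}{|v_j||u|}
=\frac1{|u|}-\frac{g_{j1}+g_{j2}-y_j}{|u||v|}.$$
Since $\sum_jy_j=2$, the sum of all these numbers is $\frac32-c(u,v)$. Now apply \eqref{hN}.
\end{proof}

Each of $u$ and $v$ has an even entry, so $\sum_{i,j}g_{ji}\geq10$. A vector of size 2 is a multiple of a permutation of $(1,1,-2)$. So if $A$ is nondegenerate, then $|u|,|v|\geq3$, and
\begin{equation}\label{cpos}
c(u,v)\geq\frac32\Big(1-\frac2{|u|}\Big)\Big(1-\frac2{|v|}\Big)\geq\frac16 .
\end{equation}

\subsection{Matrices of rank two}
For an integer vector $w$ with sum zero, call $|w|/\gcd(w)$ its size. For fixed $w$ and large $p$, this is the size of its reduction. Let $B$ be an admissible integer matrix of rank two whose entries have no common factor. Let $S$ be the largest absolute value of an entry. Write $\Sigma(B)=\rho+\kappa$, where $\rho$ and $\kappa$ are the sums of the reciprocal sizes of the rows and of the columns.

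\begin{lem}\label{lem:fixed}
Let $A$ be the reduction of $B$ modulo $p$. As $p\to\infty$,
$$p^2h(A)\geq\Big(2+\frac3S-\Sigma(B)\Big)\log p-O_B(1).$$
\end{lem}
\begin{proof}
For $0<t<1/(2S)$, the signs of the columns of $tB$ do not depend on $t$. They are all reversed for $-t$. Order the columns so that the first two signs agree.

Then for $0<|t|<1/(2S)$ we have $\tau=0$ and $C_3,R_j\leq S|t|$. Also $\sum_jm_{j1}m_{j2}\leq1$. Hence
$$N^*-N=\frac1{C_3}+\sum_j\frac{1-m_{j1}m_{j2}}{R_j}\geq\frac3{S|t|}.$$
Since $N^*\geq N$ everywhere, $\Av(N^*-N)\geq\frac6S\log p-O_B(1)$. Now use \eqref{hN} and \eqref{Nstar}.
\end{proof}

\begin{lem}\label{lem:comb}
We have $\Sigma(B)<2+3/S$.
\end{lem}
\begin{proof}
No two rows and no two columns are proportional. We may permute rows and columns, change the sign of $B$, and transpose it.

\emph{Case 1: two rows, or two columns, have size 2.} We may assume that the rows are
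$$a(1,1,-2),\quad b(1,-2,1),\quad -(a+b,\,a-2b,\,b-2a),$$
with $a,b$ coprime and $a\geq|b|$. Recall that no entry is zero. If $a=1$, then $b=1$, $S=2$ and $\Sigma=3$. If $a=2$, then $b=-1$, $S=5$ and $\Sigma=12/5$. The lemma holds in both cases.

Let $a\geq3$. The third row has no two equal entries, so $\rho\leq4/3$. The column sizes are at least $a,a,a$ for $a$ odd, and at least $a,a/2,2a$ for $a$ even. In both cases $\kappa\leq2/3+1/a$. Since $S<3a$, the lemma follows.

\emph{Case 2: at most one row and at most one column have size 2.} Then $\rho,\kappa\leq7/6$, which suffices if $S\leq8$. So assume $S\geq9$. We may also assume $\rho>1$. Then the row sizes are $2,3,k$ with $3\leq k\leq5$. It is enough to show that
\begin{equation}\label{kappa}
\kappa<\frac56+\frac3S .
\end{equation}
Write the first two rows as $a(1,1,-2)$ and $bw$, where $a,b$ are coprime and $w$ is a permutation of $(1,2,-3)$. Put $M=\max(|a|,|b|)$. Up to exchanging the first two columns, there are three choices of $w$.

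(i) $w=(1,2,-3)$. The third row is primitive, so its entries are at most 5 in absolute value. Hence $S\leq3M$, and the first column has size at least $M\geq S/3$. If neither of the other columns has size 2, then \eqref{kappa} follows. If one of them has size 2, then
$$b/a\in\{-1,\ -\tfrac13,\ \tfrac12,\ -\tfrac14,\ \tfrac23,\ -\tfrac43\}.$$
The first value gives a zero entry, and the second gives $S=6$. For the other four, the remaining column has size 7 or 8, and \eqref{kappa} holds.

(ii) $w=(1,-3,2)$. Here $|a|\neq|b|$, so $S<4M$ and $M\geq3$. The first and third columns have sizes $M$ and $|a|+|b|$ in some order. Thus
$$\kappa\leq\frac1M+\frac1{M+1}+\frac12\leq\frac56+\frac3{4M}<\frac56+\frac3S.$$

(iii) $w=(2,-3,1)$. The third row is $-(a+2b,\,a-3b,\,b-2a)$, and the gcd of its entries is 1 or 5. If it is 1, these entries are at most 5 in absolute value. This forces $|a|\leq3$, $|b|\leq2$ and $S\leq6$. So the gcd is 5. Then $15\leq S\leq4M$, and $M\geq4$.

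If $M=|b|$, the column sizes are at least $M,M,M/2$. So $\kappa\leq4/M<5/6+3/(4M)$.

If $M=|a|$, they are at least $M/2,M/3,M$. So $\kappa\leq6/M<5/6+3/(4M)$ when $M\geq7$. For $4\leq M\leq6$, coprimality and $5\mid a+2b$ leave only $(a,b)=\pm(4,3)$. This gives $k=2$, which is excluded.
\end{proof}

\subsection{Proof of the main theorem}
Part (1) of Theorem \ref{thm:main} is Lemma \ref{lem:van}. Suppose that part (2) fails. Then there is a sequence of nondegenerate admissible matrices $A$ over $\BF_p$, with $p\to\infty$, such that
$$\limsup\frac{p^2h(A)}{\log p}\leq0 .$$
By Theorem \ref{thm:asym} (2) and \eqref{cpos}, we may assume that they all have rank two. After passing to a subsequence, each of the six rows and columns either has a constant minimal vector or has size tending to infinity.

If at most two have bounded size, then $\Sigma(A)\leq1+o(1)$. This contradicts Theorem \ref{thm:asym} (1).

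So at least three have bounded size. Two of these are rows, or two are columns. The two cases are alike, so say that they are rows. They are congruent to $\alpha w$ and $\alpha'w'$, with fixed integer vectors $w,w'$ and $\alpha,\alpha'\in\BF_p^\times$. The third fixed minimal vector belongs either to a column or to the remaining row. In both cases it determines $\alpha'/\alpha$ as the reduction of a fixed rational number. In the second case we use that no two rows are proportional.

Thus $A$ is a scalar multiple of the reduction of a fixed admissible integer matrix $B$ of rank two, whose entries have no common factor. Scaling $A$ does not change $h(A)$. So Lemmas \ref{lem:fixed} and \ref{lem:comb} give a contradiction. This proves Theorem \ref{thm:main}.

The $\Delta_A$ with $A$ nondegenerate therefore form an orthogonal basis of $W_\BC$, and each has positive height. This proves Corollary \ref{cor:main}. \qed

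\end{document}
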